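# The Diameter of the Minimum Spanning Tree on High-Dimensional Tori: A Proof via Herd Immunity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimum spanning tree (MST) of the discrete torus with $V=n^d$ vertices and independent uniform edge weights, for the nearest-neighbour model with $d\ge 11$ and for sufficiently spread-out models with $d>6$. Distances in this tree are expected to scale as they do on the complete graph. We prove that its diameter has order $V^{1/3}$, both in probability and in expectation. We also show that the rescaled trees are tight in the Gromov–Hausdorff topology, and that every subsequential limit has Minkowski dimension three.

The proof views Kruskal's algorithm as an epidemic and adapts the herd immunity method of Borgs, Huang and Ikeokwu. It has two parts: (i) a lower bound, in terms of capacity, on the force of infection acting on an arbitrary set of vertices, and (ii) the deduction that the uninfected part of the torus is subcritical beyond the critical window, so that the rest of the algorithm hardly changes the metric.

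## 1 Introduction

The minimum spanning tree of a graph with random weights is a basic object of combinatorial optimization, and the standard model for optimal paths under strong disorder. Kruskal's algorithm builds it by examining the edges in order of weight, which ties its geometry to percolation. For the complete graph on $V$ vertices, Addario-Berry, Broutin and Reed [ABR] proved that the expected diameter has order $V^{1/3}$. Addario-Berry, Broutin, Goldschmidt and Miermont [ABGM] then showed that the tree, rescaled by $V^{-1/3}$, converges to a random real tree of Minkowski dimension three.

This behaviour is conjectured to be universal, and the high-dimensional torus is one of the standard examples for which it is predicted [ABGM, AS]. A lower bound of order $V^{1/3}$ on the diameter follows from results on critical clusters [HH2]. To our knowledge, no matching upper bound was known in any fixed dimension, even at the level of the exponent. We prove such a bound, and we also confirm the predicted dimension. We do not identify the scaling limit.

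The difficulty is that the algorithm does not end in the critical window. There the largest cluster has only about $V^{2/3}$ vertices, and almost all vertices are attached later. On the complete graph, deleting the giant component leaves a smaller complete graph, which is visibly subcritical. On the torus, it leaves an irregular subgraph for which no such calculation is available.

Borgs, Huang and Ikeokwu [BHI] met a similar obstacle for the SIR epidemic on the stochastic block model, where their estimates deteriorate as the time horizon grows. They follow the *active half-edges* leaving the infected set, which determine the force of infection. They show that the epidemic must pass the *herd immunity threshold*, after which new outbreaks are subcritical and contribute little. The infinite horizon is thereby reduced to a bounded one.

We use the same strategy. Time is the weight $p$ currently examined by Kruskal's algorithm. The infected set is the cluster $K_p$ containing a fixed large critical cluster, and the active half-edges are the edges leaving $K_p$. A susceptible cluster stays uninfected only if none of the active half-edges pointing to it fires. We show that every set of large capacity receives many active half-edges on average. Large susceptible clusters therefore cannot persist, and the complement of $K_p$ becomes subcritical.

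Section 2 states the results, and Section 3 collects preliminary estimates, whose longer proofs are in the appendices. Section 4 treats a bounded part of the critical window. Section 5 establishes herd immunity and extends the analysis to the whole algorithm. Section 6 proves the lower bounds and computes the dimension, and Section 7 discusses the method and its limits.

## 2 Notation and Statements of Results

### 2.1 Notation

Let $\mathbb T=(\mathbb Z/n\mathbb Z)^d$ and $V=n^d$. We write $|x-y|$ for the $\ell^\infty$ distance on $\mathbb T$, $B_r(v)$ for its closed balls, and $\langle x\rangle=\max\{1,|x|\}$. For $S\subset\mathbb T$, let $\partial S$ be the set of oriented edges from $S$ to its complement. An edge *touches* $S$ if it has an endpoint in $S$. We identify vertex sets with induced subgraphs. Paths are self-avoiding.

Positive constants $c,C$ depend only on the model and may change from line to line. Numbered constants are fixed. We use the van den Berg–Kesten (BK) inequality and Russo's formula as stated in [Gr].

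### 2.2 Model Definition

Fix a connected, translation invariant graph on $\mathbb Z^d$ of degree $D$, whose edges have $\ell^\infty$ length at most $L$. Let $p_c$ be its critical probability for bond percolation. We give $\mathbb T$ the quotient graph structure, and always take $n$ larger than a constant depending on the model.

**Definition 2.1 (Minimum Spanning Tree).** Give the edges of $\mathbb T$ independent labels, uniform on $[0,1]$. The MST $\mathcal T$ is the spanning tree with the smallest sum of labels. We write $\operatorname{dist}$ for its graph metric.

An edge is *$p$-open* if its label is at most $p$. Let $\mathcal C_p(x)$ be the $p$-open cluster of $x$, and let $\mathbb P_p$ be the law of the $p$-open edges. Set
$$\chi(p)=\mathbb E|\mathcal C_p(0)|,\qquad \tau(x,y)=\mathbb P_{p_c}(x\leftrightarrow y),\qquad p(\lambda)=\min\{1,\,p_c+\lambda V^{-1/3}\}.$$
All of these refer to the torus.

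**Assumption 2.2.** We have $d\ge7$ and, uniformly in $n$,

i) $cV^{-2/3}\le\tau(x,y)\le C\big(\langle x-y\rangle^{2-d}+V^{-2/3}\big)$ for all $x,y\in\mathbb T$;

ii) $\chi(p_c-\delta)\le C/\delta$ for $0<\delta\le p_c$.

**Remark 2.3.** The assumption is known for the nearest-neighbour model with $d\ge11$ and for sufficiently spread-out models with $d>6$. Part i) is the plateau theorem of Hutchcroft, Michta and Slade [HMS]. Part ii) holds on $\mathbb Z^d$ by [AN, HS, FH]. It passes to the torus because cluster sizes there are stochastically smaller [HH1]. Our theorems are therefore unconditional for these models.

### 2.3 Statements of Results

Assumption 2.2 is in force throughout. Our main result determines the order of the diameter.

**Theorem 2.4 (Diameter).** *For all $y\ge1$,*
$$\mathbb P\big(\operatorname{diam}\mathcal T\ge yV^{1/3}\big)\le Ce^{-cy^{1/24}},\qquad \mathbb P\big(\operatorname{diam}\mathcal T<y^{-1}V^{1/3}\big)\le Cy^{-2/3}.$$
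*In particular, $cV^{1/3}\le\mathbb E\operatorname{diam}\mathcal T\le CV^{1/3}$.*

The upper bound comes from the next theorem. It says that, on the scale $V^{1/3}$, the tree is nearly complete once $\lambda$ is a large constant.

**Theorem 2.5 (Reduction to a Bounded Window).** *There is a constant $b_0$ such that for $b\ge b_0$ the following holds with probability at least $1-Ce^{-cb^{1/4}}$. There is a $p_c$-cluster $W$ such that, writing $K_p$ for the $p$-cluster containing $W$,*
$$\max_{x\in\mathbb T}\operatorname{dist}\big(x,K_{p(\lambda)}\big)\le C\,\frac{(b+\log^2\lambda)^7}{\lambda}\,V^{1/3}\qquad\text{for all }\lambda\in\{2b,4b,8b,\dots\}.\tag{1}$$

We can also describe the tree at all smaller scales. Let $N(r)$ be the least number of $\operatorname{dist}$-balls of radius $r$ that cover $\mathbb T$.

**Theorem 2.6 (Covering Numbers).** *For every $\eta>0$ there is $A<\infty$, independent of $n$, such that with probability at least $1-\eta$,*
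$$\frac{\rho^{-3}}{A\,(1+\log(1/\rho))^{6}}\le N(\rho V^{1/3})\le A\rho^{-3}(1+\log(1/\rho))^{44}\qquad\text{for all }\rho\in[V^{-1/3},1].$$

**Corollary 2.7.** *The spaces $(\mathbb T,V^{-1/3}\operatorname{dist})$ are tight in the Gromov–Hausdorff topology. Every subsequential limit in distribution is almost surely a compact real tree of Minkowski dimension $3$.*

### 2.4 Related Work

The closest earlier work is [ABR], from which we take the idea of summing the growth of the diameter over a sequence of values of $p$. The scaling limit of [ABGM] was extended to the random 3-regular graph in [AS]. These arguments rely on the exact structure of the random graphs involved. For comparison, the *uniform* spanning tree of a high-dimensional torus has diameter of order $V^{1/2}$ [MNS].

Percolation on high-dimensional tori is well understood inside the critical window [BCHSS, HH1, HH2, HMS]. On $\mathbb Z^d$, there has been recent progress on the slightly supercritical infinite cluster [GHL], and the minimal spanning forest has been shown to be disconnected in high dimensions [MSF]. We do not use these last two works.

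From [BHI] we take the strategy described in the introduction, but no theorem. Several of our tools have other sources.

- The sprinkling identity in Lemma 5.2 is a version of an argument of Hutchcroft [Hu3]. Diskin, Easo, Radhakrishnan, Sudakov and Tassion [DERST] combine that argument with a lower bound on the number of edges along which a set touches the infinite cluster, for fixed $p>p_c$. We need a bound of the correct order near $p_c$, on a finite graph. This is Lemma 5.1, whose use of Russo's formula follows Duminil-Copin and Tassion [DT].
- Splitting a cluster into pieces before applying BK is taken from [Hu1]. The entropy comparison in Appendix A is taken from [DM, Hu2].
- Lemma 3.6 is in the spirit of the regularity theory of Kozma and Nachmias [KN]. A related notion of capacity for critical percolation is studied in [ASS].

## 3 Preliminaries

### 3.1 Trees

We use the standard minimax property of the MST:

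**(M)** If $x$ and $y$ lie in the same $p$-cluster, then the path joining them in $\mathcal T$ is $p$-open.

In particular, $\mathcal T$ restricts to a spanning tree of each $p$-cluster.

**Lemma 3.1.** *Let $s$ be a positive integer. A finite connected graph with maximum degree at most $D$ and at least $s$ vertices can be partitioned into connected sets, called pieces, with between $s$ and $(D+1)s$ vertices.*

*Proof.* Root a spanning tree. Remove a minimal subtree of descendants with at least $s$ vertices. It has at most $1+D(s-1)\le Ds$ vertices. Repeat while at least $s$ vertices remain. Any remainder is connected and adjacent to the last piece, so we add it to that piece. ∎

**Lemma 3.2.** *A tree containing $M$ vertex-disjoint paths of length at least $\ell$ contains $M$ vertices at mutual distance at least $\ell/2$.*

*Proof.* Root the tree. On path $i$, let $u_i$ be the vertex nearest the root, and let $v_i$ be an endpoint at distance at least $\ell/2$ from $u_i$. Suppose $j\ne i$ and $u_j$ is at least as deep as $u_i$. Then $v_i$ is not a descendant of $u_j$, since otherwise $u_j$ would lie on path $i$. Hence the path from $v_j$ to $v_i$ passes through $u_j$. ∎

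### 3.2 Estimates Near the Critical Point

The next two lemmas are proved in Appendix A. Much of the first is well known.

**Lemma 3.3.** *Let $p=p_c+\varepsilon\in[p_c,1]$ and $m,\ell\ge1$.*

*(a) $\mathbb P(|\mathcal C_p(0)|\ge m)\le C(\varepsilon+m^{-1/2})$. Consequently $\mathbb E[|\mathcal C_p(0)|\wedge m]\le C(\varepsilon m+\sqrt m)$.*

*(b) The probability that a $p$-open path of length at least $\ell$ starts at $0$ is at most $C(\varepsilon+1/\ell)$.*

*(c) There is $c_0>0$ such that $\mathbb P(|\mathcal C_{p_c}(0)|\ge m)\ge cm^{-1/2}$ for $m\le c_0V^{2/3}$.*

*(d) The expected number of vertices joined to $0$ by a $p_c$-open path of length at most $\ell$ is at most $C\ell$.*

By monotonicity, the upper bounds also hold in every subgraph of $\mathbb T$.

**Lemma 3.4.** *There is $c_1>0$ such that for $1\le s\le c_1V^{2/3}$, the probability that every $p_c$-cluster has fewer than $s$ vertices is at most $\exp(-cVs^{-3/2})$.*

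### 3.3 Capacity

**Definition 3.5.** Let $g(x,y)=\langle x-y\rangle^{2-d}+V^{-2/3}$. The *capacity* of a nonempty set $S\subset\mathbb T$ is
$$\operatorname{cap}(S)=\max_{\emptyset\ne S'\subset S}\ \frac{|S'|}{\max_{w\in S'}\sum_{x\in S'}g(x,w)}.$$

Clearly $\operatorname{cap}(S)\le|S|$. Let $\mu_S$ be the uniform measure of total mass $\operatorname{cap}(S)$ on a maximizing set $S'$. Given any $w\in\mathbb T$, let $w'$ be a nearest point of $S'$. Then $|x-w'|\le2|x-w|$ for all $x\in S'$, so $g(x,w)\le2^{d-2}g(x,w')$. Assumption 2.2 i) therefore gives
$$\sum_x\mu_S(x)\tau(x,w)\le C\qquad\text{for all }w\in\mathbb T.\tag{2}$$

Large open connected sets have large capacity. We prove the following in Appendix B. It is important that the error depends only on $\lambda$ and $t$, and not separately on $V$.

**Lemma 3.6.** *Let $0<\varepsilon<1-p_c$, $\lambda=\varepsilon V^{1/3}$ and $2\le t\le\lambda$. With probability at least $1-C\lambda^3e^{-t/2}$, every set of at least $t^3\varepsilon^{-2}$ vertices that is connected by $(p_c+\varepsilon)$-open edges has capacity at least $ct^2\varepsilon^{-2}$.*

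## 4 The Tree in a Bounded Window

By (M), distances in $\mathcal T$ are controlled by lengths of open paths. These paths need not be geodesics of the percolation cluster, so we bound the *longest* open path. We do this in an arbitrary subgraph, because we will later apply the bound to the susceptible set.

Call an induced subgraph $H$ of $\mathbb T$ *$(p,s)$-subcritical* if, with probability at least $1/2$, all $p$-clusters of $H$ have fewer than $s$ vertices. This is a deterministic property of $H$.

**Lemma 4.1.** *There is $c_2\in(0,1]$ with the following property. Let $p=p_c+\varepsilon\in(p_c,1)$, $s\ge\varepsilon^{-2}$ and $t\ge1$, and let $H$ be $(p,s)$-subcritical. If $p\le p'\le\min\{1,p+c_2/(\varepsilon s)\}$, then*
$$\mathbb P\big(H\text{ contains a $p'$-open path of length at least }Ct\varepsilon s\big)\le C\varepsilon^3Ve^{-t}.$$

*Proof.* Write $\mathcal C^H_q(x)$ for clusters in $H$, and let $\chi_H(q)=\max_x\mathbb E|\mathcal C_q^H(x)|$.

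We first bound $\chi_H(p)$. Suppose $|\mathcal C^H_p(x)|\ge(k+1)(D+1)\lceil s\rceil$. By Lemma 3.1 the cluster splits into at least $k+1$ pieces of size at least $s$, one of which contains $x$. By BK and Lemma 3.3(a), this has probability at most
$$\mathbb P(|\mathcal C^H_p(x)|\ge s)\,2^{-k}\le C\varepsilon2^{-k}.$$
Summing over $k\ge0$, and using Lemma 3.3(a) for smaller sizes, we get $\chi_H(p)\le C_1\varepsilon s$ for some $C_1\ge1$.

Russo's formula and BK give $\frac{d}{dq}\mathbb E|\mathcal C_q^H(x)|\le D\chi_H(q)^2$. Hence $1/\chi_H(p')\ge1/\chi_H(p)-D(p'-p)$. Taking $c_2=1/(2C_1D)$ gives
$$\chi_H(p')\le\bar\chi:=2C_1\varepsilon s.$$
Note that $\bar\chi\ge1/\varepsilon$ and $p'\le p_c+2\varepsilon$.

Now let $k=\lceil t\rceil$ and $\ell=\lceil ek\bar\chi\rceil$. Call $(v_1,\dots,v_k)$ a *chain* if the following events occur disjointly in $H$ at level $p'$:

- a path of length $\ell$ starts at $v_1$;
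- $v_i\leftrightarrow v_{i+1}$, for each $1\le i<k$;
- a path of length $\ell$ starts at $v_k$.

By BK and Lemma 3.3(b), the expected number of chains is at most $CV\bar\chi^{k-1}\varepsilon^2$. An open path of length $3\ell$ yields at least $\binom\ell k\ge(e\bar\chi)^k$ chains, by choosing the $v_i$ in order from its middle third. By Markov's inequality, such a path exists with probability at most $CV\varepsilon^2e^{-k}/\bar\chi\le C\varepsilon^3Ve^{-t}$. ∎

**Lemma 4.2.** *Let $\lambda,t\ge1$ and $p(\lambda)<1$. With probability at least $1-C\lambda^3e^{-t}$, every $p(\lambda)$-cluster has diameter at most $Ct\lambda^2V^{1/3}$ in $\mathcal T$.*

*Proof.* Let $\varepsilon=\lambda V^{-1/3}$ and $s\ge\varepsilon^{-2}$. By Lemma 3.3(a) and Markov's inequality, a $p(\lambda)$-cluster with at least $s$ vertices exists with probability at most $C\varepsilon V/s$. So $\mathbb T$ is $(p(\lambda),s)$-subcritical when $s$ is a large constant multiple of $\varepsilon V$. Apply Lemma 4.1 and (M). ∎

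This bound grows with $\lambda$ and is useless for the whole tree. The next section removes this limitation.

## 5 The Tree Beyond the Window

Fix a connected set $W\ni0$, and let $\mathbb P^W$ be the law of the labels given $\mathcal C_{p_c}(0)=W$. Under $\mathbb P^W$, the labels of edges not inside $W$ are independent. They are uniform on $(p_c,1]$ for edges in $\partial W$, and uniform on $[0,1]$ for edges not touching $W$.

For $p\ge p_c$, the infected set is $K_p=\mathcal C_p(0)\supset W$. Given $K_p$, the labels of edges not inside $K_p$ are again independent. They are uniform on $(p,1]$ for edges in $\partial K_p$, and uniform on $[0,1]$ for edges not touching $K_p$.

### 5.1 Force of the Infection

For a nonempty set $S\subset\mathbb T\setminus W$, let $K_q^S$ consist of $W$ and the vertices joined to $W$ by $q$-open paths avoiding $S$. Let $X_q(S)$ be the number of edges between $S$ and $K^S_q$. As long as $S$ is uninfected, this is the number of active half-edges pointing to $S$. It depends only on the labels of edges that do not touch $S$.

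**Lemma 5.1.** *For $p_c<q<1$,*
$$\mathbb E^WX_q(S)\ge c\,(q-p_c)\,V^{-2/3}\operatorname{cap}(W)\operatorname{cap}(S).$$

*Proof.* We begin with an inequality for deterministic sets $\Lambda$ with $S\subset\Lambda\subset\mathbb T\setminus W$. Let $X(\Lambda)$ be the number of edges from $S$ to $\mathbb T\setminus\Lambda$, and let
$$Y_p(\Lambda)=\sum_{\substack{(w,z)\in\partial S\\ z\in\Lambda}}\ \sum_{\substack{(u,v)\in\partial\Lambda\\ u\notin S}}\mathbb P_p(z\leftrightarrow u\text{ in }\Lambda\setminus S).$$

Take $x\in S$ and $y\in W$, and consider an open path from $x$ to $y$ in unconditioned critical percolation. Let $(u,v)$ be its first edge leaving $\Lambda$. If $u\notin S$, let $(w,z)$ be its last edge leaving $S$ before it reaches $u$. By BK,
$$\tau(x,y)\le\sum_{\substack{(u,v)\in\partial\Lambda\\u\in S}}\tau(x,u)\tau(v,y)+\sum_{\substack{(w,z)\in\partial S\\ z\in\Lambda}}\ \sum_{\substack{(u,v)\in\partial\Lambda\\ u\notin S}}\tau(x,w)\,\mathbb P_{p_c}(z\leftrightarrow u\text{ in }\Lambda\setminus S)\,\tau(v,y).$$
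Sum this against $\mu_S(x)\mu_W(y)$. Use $\tau(x,y)\ge cV^{-2/3}$ on the left, and use (2) twice on the right. Since $Y_p$ is nondecreasing in $p$, we obtain
$$\Phi:=cV^{-2/3}\operatorname{cap}(W)\operatorname{cap}(S)\le X(\Lambda)+Y_p(\Lambda)\qquad\text{for all }p\ge p_c.\tag{3}$$

Now let $\Lambda_p=\mathbb T\setminus K_p^S$, and set
$$m(p)=\mathbb E^WX_p(S)=\mathbb E^WX(\Lambda_p)=\sum_{(w,z)\in\partial S}\mathbb P^W(z\in K_p^S).$$
Under $\mathbb P^W$, an edge not inside $W$ is $p$-open with probability $\pi(p)=p$ or $\pi(p)=(p-p_c)/(1-p_c)$. In both cases $\pi'/(1-\pi)=1/(1-p)$. By Russo's formula, $(1-p)m'(p)$ is therefore the expected number of closed pivotal edges for $\{z\in K^S_p\}$, summed over $(w,z)\in\partial S$.

Such edges exist only if $z\in\Lambda_p$. They are then exactly the edges $(u,v)\in\partial\Lambda_p$ with $u\notin S$ and $z\leftrightarrow u$ in $\Lambda_p\setminus S$. The value of $\Lambda_p$ is determined by edges touching $K_p^S$. So, given $\Lambda_p$, the edges inside $\Lambda_p\setminus S$ are independent and open with probability $p$. Thus
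$$(1-p)\,m'(p)=\mathbb E^WY_p(\Lambda_p).$$

Applying (3) to $\Lambda_p$ and taking expectations gives $\Phi\le m(p)+m'(p)$. Since $m$ is nonnegative and nondecreasing, integration over $[p_c,q]$ yields $(q-p_c)\Phi\le2m(q)$. ∎

### 5.2 Herd Immunity

We next show that a cluster of large capacity is unlikely to escape the infection.

**Lemma 5.2.** *Let $p=p_c+\varepsilon\in(p_c,1)$, $s\ge\varepsilon^{-2}$ and $M>0$. For every vertex $x$,*
$$\mathbb P^W\big(x\notin K_p,\ |\mathcal C_p(x)|\ge s,\ \operatorname{cap}(\mathcal C_p(x))\ge M\big)\le C\varepsilon\exp\big(-c\,\varepsilon^2MV^{-2/3}\operatorname{cap}(W)\big).$$

*Proof.* Let $q=p_c+\varepsilon/2$ and $\gamma=(1-q)/(1-p)$, so that $\gamma\ge e^{\varepsilon/2}$. Let $\mathcal C'$ be the $p$-cluster of $x$ in $\mathbb T\setminus K_q$, with $\mathcal C'=\emptyset$ if $x\in K_q$. Let $J$ be the number of edges between $\mathcal C'$ and $K_q$.

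We have $x\notin K_p$ exactly when $\mathcal C'\ne\emptyset$ and all $J$ of these edges have labels above $p$. In that case $\mathcal C_p(x)=\mathcal C'$. Given $K_q$ and $\mathcal C'$, the $J$ labels are independent and uniform on $(q,1]$, so they all exceed $p$ with probability $\gamma^{-J}$. Therefore
$$\mathbb E^W\big[\gamma^J;\ x\notin K_p,\ |\mathcal C_p(x)|\ge s\big]=\mathbb P^W(|\mathcal C'|\ge s)\le C\varepsilon,\tag{4}$$
where the last step is Lemma 3.3(a) in the subgraph $\mathbb T\setminus K_q$.

We now evaluate the left side by conditioning on $\mathcal C_p(x)$ instead. Let $S\subset\mathbb T\setminus W$. On the event $\{\mathcal C_p(x)=S\}$ we have $K_q=K_q^S$, and hence $J=X_q(S)$. This event depends only on edges touching $S$, so it is independent of $X_q(S)$. By Jensen's inequality, the left side of (4) is at least
$$\sum_{\substack{S\subset\mathbb T\setminus W\\|S|\ge s}}\mathbb P^W(\mathcal C_p(x)=S)\exp\Big(\frac\varepsilon2\,\mathbb E^WX_q(S)\Big).$$
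Restrict the sum to sets with $\operatorname{cap}(S)\ge M$ and apply Lemma 5.1. ∎

**Lemma 5.3 (Herd Immunity).** *Suppose $\operatorname{cap}(W)\ge V^{2/3}/b$ with $b\ge2$. Let $p=p_c+\varepsilon<1$, $\lambda=\varepsilon V^{1/3}$, $b\le t\le\lambda$ and $s\ge t^3\varepsilon^{-2}$. Then*
$$\mathbb P^W\big(\mathbb T\setminus K_p\text{ is not }(p,s)\text{-subcritical}\big)\le C\lambda^3e^{-ct}.$$

*Proof.* Let $\mathcal B$ be the event that some $p$-cluster other than $K_p$ has at least $s$ vertices. Such a cluster lies in $\mathbb T\setminus W$, where the labels have their unconditioned law. By Lemma 3.6, outside an event of probability $C\lambda^3e^{-t/2}$, it has capacity at least $M=ct^2\varepsilon^{-2}$.

By Lemma 5.2, the expected number of clusters other than $K_p$ with this size and capacity is at most
$$\frac Vs\,C\varepsilon\,e^{-ct^2/b}\le C\lambda^3e^{-ct}.$$
Hence $\mathbb P^W(\mathcal B)\le C\lambda^3e^{-ct}$.

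Given $K_p$, the labels inside $\mathbb T\setminus K_p$ are independent and uniform. So if this graph is not $(p,s)$-subcritical, then $\mathbb P^W(\mathcal B\mid K_p)>1/2$. The probability in the statement is thus at most $2\,\mathbb P^W(\mathcal B)$. ∎

### 5.3 Proof of Theorem 2.5

We may assume $p(2b)<1$, since otherwise $K_{p(\lambda)}=\mathbb T$ for all $\lambda$ in (1). In particular $b\le V^{1/3}$. Put $t(\lambda)=b+\log^2\lambda$. If $b_0$ is large, then $t(\lambda)\le\lambda$ for all $\lambda\ge2b$.

*Step 1: a fixed initial cluster.* Suppose $\operatorname{cap}(W)\ge V^{2/3}/b$. We show that (1) holds with $\mathbb P^W$-probability at least $1-Ce^{-cb}$.

Fix $\lambda\in\{2b,4b,\dots\}$ with $p(\lambda)<1$. Set $\varepsilon=\lambda V^{-1/3}$, $t=t(\lambda)$ and $s=t^3\varepsilon^{-2}$. Divide $[p(\lambda),p(2\lambda)]$ into at most $Ct^3$ intervals $[p,p']$ of length at most $c_2/(2\varepsilon s)$. Each left endpoint satisfies $\varepsilon\le p-p_c\le2\varepsilon$.

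For one such interval, apply Lemma 5.3, and then apply Lemma 4.1 conditionally on $K_p$ with $H=\mathbb T\setminus K_p$. Outside an event of probability $C\lambda^3e^{-ct}$, all $p'$-open paths in $\mathbb T\setminus K_p$ have length at most $Ct^4/\varepsilon$.

If $x\in K_{p'}$, then the tree path from $x$ to $0$ is $p'$-open by (M). Until it first hits $K_p$, it lies in $\mathbb T\setminus K_p$. Hence $\operatorname{dist}(x,K_p)\le Ct^4/\varepsilon$. Adding up over the intervals gives
$$\max_{x\in K_{p(2\lambda)}}\operatorname{dist}(x,K_{p(\lambda)})\le C\,\frac{t(\lambda)^7}{\lambda}V^{1/3},\tag{5}$$
outside an event of probability $Ct^3\lambda^3e^{-ct}$.

These probabilities sum over $\lambda$ to at most $Ce^{-cb}$. Since $t(2^j\lambda)\le2(1+j^2)\,t(\lambda)$, the right sides of (5) for $\lambda,2\lambda,4\lambda,\dots$ sum to at most a constant times the first. As $K_1=\mathbb T$, this proves (1).

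*Step 2: all initial clusters at once.* Call a $p_c$-cluster *deficient* if its capacity is at least $V^{2/3}/b$ and (1) fails for it. A deficient cluster has at least $V^{2/3}/b$ vertices. By translation invariance, Step 1 and Lemma 3.3(a), the expected number of deficient clusters is at most
$$\frac{V}{V^{2/3}/b}\,\mathbb P\big(|\mathcal C_{p_c}(0)|\ge V^{2/3}/b\big)\,Ce^{-cb}\le Cb^{3/2}e^{-cb}.$$

*Step 3: existence of an initial cluster.* By Lemma 3.4, with probability at least $1-e^{-cb^{3/4}}$ some $p_c$-cluster has at least $b^{-1/2}V^{2/3}$ vertices. Apply Lemma 3.6 with $t=b^{1/4}$ and $\lambda=b^{5/8}$, so that $t^3\varepsilon^{-2}=b^{-1/2}V^{2/3}$. Outside an event of probability $Ce^{-cb^{1/4}}$, this cluster has capacity at least $cb^{-3/4}V^{2/3}$, which exceeds $V^{2/3}/b$ for large $b_0$. Together with Step 2, this proves the theorem. ∎

### 5.4 Proof of the Upper Bound in Theorem 2.4

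Let $b\ge b_0$. If $p(2b)=1$, then $\operatorname{diam}\mathcal T\le V\le Cb^2V^{1/3}$.

Otherwise, use Theorem 2.5 with $\lambda=2b$, and Lemma 4.2 with $\lambda=2b$ and $t=b$. With probability at least $1-Ce^{-cb^{1/4}}$, every vertex is within distance $Cb^6V^{1/3}$ of $K_{p(2b)}$, and this cluster has diameter at most $Cb^3V^{1/3}$ in $\mathcal T$. Thus
$$\mathbb P\big(\operatorname{diam}\mathcal T>Cb^6V^{1/3}\big)\le Ce^{-cb^{1/4}}.$$
Taking $b$ to be a small constant multiple of $y^{1/6}$ gives the claim for large $y$. For bounded $y$ it holds after increasing $C$. ∎

## 6 Lower Bounds and Covering Numbers

Both lower bounds come from long paths inside critical clusters.

**Lemma 6.1.** *Let $s\le c_0V^{2/3}$ be a positive integer, and let $\eta\in(0,1)$ satisfy $\eta\sqrt s\ge1$. With probability at least $1-C(\eta+sV^{-2/3})$, the tree $\mathcal T$ contains at least $cVs^{-3/2}$ vertex-disjoint paths of length at least $\eta\sqrt s$.*

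*Proof.* Let $Z$ count the vertices whose $p_c$-cluster has at least $s$ vertices. By Lemma 3.3(c), $\mathbb EZ\ge cVs^{-1/2}$. If two counted vertices are not connected, the corresponding events occur disjointly. So BK and Assumption 2.2 i) give $\operatorname{Var}Z\le V\chi(p_c)\le CV^{4/3}$. By Chebyshev's inequality, $Z\ge\frac12\mathbb EZ$ outside an event of probability $CsV^{-2/3}$.

Apply Lemma 3.1 to the restriction of $\mathcal T$ to each cluster of size at least $s$. Suppose a piece has diameter less than $\eta\sqrt s$. Then each of its vertices is joined to at least $s$ vertices by $p_c$-open paths of length at most $\eta\sqrt s$. By Lemma 3.3(d) and Markov's inequality, the expected number of vertices with this property is at most $C\eta Vs^{-1/2}$. Their number is therefore at most $\frac14\mathbb EZ$ outside an event of probability $C\eta$.

The remaining pieces contain at least $\frac14\mathbb EZ$ vertices in total, and at most $(D+1)s$ each. Each contains a path of the required length. ∎

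*Proof of the lower bound in Theorem 2.4.* We may assume that $y$ exceeds a large constant and that $y\le V^{1/3}$. Apply Lemma 6.1 with $\eta=y^{-2/3}$ and $s=\lceil\eta V^{2/3}\rceil$, for which $\eta\sqrt s\ge V^{1/3}/y$. The bounds on the expectation follow from the two tail bounds. ∎

*Proof of Theorem 2.6.* Let $b$ be large, and write $\mathcal L=1+\log(1/\rho)$. We show that both bounds hold, with $A$ depending on $b$, outside an event of probability $C/b$.

For the upper bound, let $\lambda_j=2^jb$ for $j\ge1$. Suppose $p(\lambda_j)<1$, and set $\ell_j=\lceil V^{1/3}/\lambda_j\rceil$. Let $Z_j$ count the vertices from which two edge-disjoint $p(\lambda_j)$-open paths of length $\ell_j$ start. By BK and Lemma 3.3(b), $\mathbb EZ_j/\ell_j\le C\lambda_j^3$. Outside an event of probability $C/b$, we therefore have both (1) and $Z_j/\ell_j\le bj^2\lambda_j^3$ for all such $j$.

Take a maximal subset of $K_{p(\lambda_j)}$ with mutual distances greater than $4\ell_j$. If it has more than one point, follow the tree path from each point towards another. The vertices at distances $\ell_j,\dots,2\ell_j$ along it are counted by $Z_j$, and different points give disjoint sets of such vertices. So the subset has at most $1+Z_j/\ell_j$ points. Together with (1), this gives
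$$N\big(C(b+\log^2\lambda_j)^7\,V^{1/3}/\lambda_j\big)\le Cbj^2\lambda_j^3.$$
The same bound holds when $p(\lambda_j)=1$, because then $V\le C\lambda_j^3$.

Choose the least $j$ for which this radius is at most $\rho V^{1/3}$. Then $\lambda_j\le C(b)\rho^{-1}\mathcal L^{14}$ and $j\le C(b)\mathcal L$, which gives the upper bound.

For the lower bound, set $\sigma_j=2^{-j}V^{2/3}/b$ and $\eta_j=1/(b(1+j)^2)$ for $j\ge0$. Apply Lemma 6.1 with $s=\lceil\sigma_j\rceil$ for each $j$ satisfying $\eta_j\sqrt{\sigma_j}\ge1$. The total probability of failure is at most $C/b$.

Given $\rho$, let $j$ be the largest index with $\eta_j\sqrt{\sigma_j}>4\rho V^{1/3}$. If there is none, then $\rho\ge c(b)$ and the bound $N\ge1$ suffices. Otherwise Lemma 3.2 gives at least $cV\sigma_j^{-3/2}\ge c2^{3j/2}$ vertices at mutual distance greater than $2\rho V^{1/3}$. By maximality of $j$, we have $2^{j/2}\ge c(b)\rho^{-1}\mathcal L^{-2}$. This gives the lower bound. ∎

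*Proof of Corollary 2.7.* Tightness follows from Theorems 2.4 and 2.6 and Gromov's compactness criterion. For radii $\rho<V^{-1/3}$, use the trivial bound $N\le V\le\rho^{-3}$.

Along a convergent subsequence, use Skorokhod's representation to make the convergence almost sure. The limit is a compact real tree, being a limit of trees whose edge lengths tend to zero. With probability at least $1-\eta$, the bounds of Theorem 2.6 hold for infinitely many $n$ in the subsequence.

If two spaces are at Gromov–Hausdorff distance less than $\delta$, a cover of one by balls of radius $\rho$ gives a cover of the other by equally many balls of radius $\rho+2\delta$. The bounds therefore pass to the limit, with a different $A$, for all $\rho\le1/2$. So the limit has Minkowski dimension $3$ with probability at least $1-\eta$, and $\eta$ is arbitrary. ∎

## 7 Discussion

### 7.1 Herd Immunity

In [BHI], herd immunity means that an explicit finite matrix has spectral radius below one. Here its role is played by the quantity $D(p'-p)\chi_H(p)$, with $H=\mathbb T\setminus K_p$. This is, roughly, the mean number of further susceptible clusters reached from a given one as the level rises from $p$ to $p'$. Lemmas 4.1 and 5.3 keep it below $1/2$ for steps of length $\varepsilon/\operatorname{polylog}\lambda$.

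As in [BHI], the threshold is shown to be crossed without computing the final state. We never determine the size or shape of $K_p$. It is enough to know that the active half-edges present at an earlier level would have infected any large cluster that remained.

### 7.2 Extensions

Theorem 2.5 reduces the conjectured Gromov–Hausdorff scaling limit to a question about bounded $\lambda$, where one must identify the limit of $\mathcal T$ restricted to the large clusters. We have not done this. Nor do we treat the uniform measure on the tree: for two uniformly chosen vertices, we obtain the upper bound of order $V^{1/3}$ on their distance, but no lower bound. The exponent $1/24$ and the powers of logarithms are not optimized.

The Euclidean structure enters mainly through (2) and Lemma 3.6. We therefore expect the method to apply to other transitive graphs whose critical two-point function has a plateau.

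# Appendix

## A Estimates Near the Critical Point

*Proof of Lemma 3.3.* Let $\delta_0=\frac12\min\{p_c,1-p_c\}$ and $0<\delta\le\delta_0$. We first show that every event $\mathcal A$ determined by the open cluster of $0$ satisfies
$$\mathbb P_{p_c+\delta}(\mathcal A)\le2\,\mathbb P_{p_c-\delta}(\mathcal A)+C\delta.\tag{6}$$
Explore the edges touching the cluster one at a time. By the chain rule, the relative entropy of the exploration under $p_c-\delta$ with respect to $p_c+\delta$ is at most $C\delta^2D\chi(p_c-\delta)\le C\delta$. Relative entropy dominates squared Hellinger distance, so
$$\Big|\sqrt{\mathbb P_{p_c+\delta}(\mathcal A)}-\sqrt{\mathbb P_{p_c-\delta}(\mathcal A)}\Big|\le\sqrt{C\delta},$$
and (6) follows. Below, the desired bounds are trivial whenever the chosen $\delta$ exceeds $\delta_0$.

(a) Take $\delta=\max\{\varepsilon,m^{-1/2}\}$. By monotonicity, (6) and Markov's inequality, the probability is at most $2\chi(p_c-\delta)/m+C\delta\le C\delta$. Summing the tail bound gives the second claim.

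(b) Let $a_p(\ell)$ be the probability in question, for integer $\ell$. If an open path of length $2\ell$ starts at $0$, then for each of its first $\ell$ vertices $v$, the events $\{0\leftrightarrow v\}$ and {an open path of length $\ell$ starts at $v$} occur disjointly. So BK gives $a_p(2\ell)\le\chi(p)a_p(\ell)/\ell$. Combined with (6),
$$a_{p_c+\delta}(2\ell)\le\frac{C_2}{\delta\ell}\,a_{p_c}(\ell)+C\delta.\tag{7}$$
Taking $\delta=4C_2/\ell$ yields $a_{p_c}(2\ell)\le\frac14a_{p_c}(\ell)+C/\ell$. Induction over powers of two and monotonicity give $a_{p_c}(\ell)\le C/\ell$. Now use (7) again with $\delta=\max\{\varepsilon,1/\ell\}$.

(c) By (a), there is $C_3\ge1$ such that $\mathbb E[|\mathcal C_p(0)|\wedge m]\le C_3\sqrt m$ for all $p\le p_c$. We have $\chi(0)=1$ and $\chi(p_c)\ge cV^{1/3}$. So for $m\le c_0V^{2/3}$ with $c_0$ small, there is $p\le p_c$ with $\chi(p)=2C_3\sqrt m$. Then
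$$\mathbb E\big[|\mathcal C_p(0)|;\ |\mathcal C_p(0)|\ge m\big]\ge\chi(p)/2.$$
The tree-graph inequality [AN] gives $\mathbb E|\mathcal C_p(0)|^2\le\chi(p)^3$. By Cauchy–Schwarz, $\mathbb P(|\mathcal C_p(0)|\ge m)\ge1/(4\chi(p))$. The claim follows by monotonicity in $p$.

(d) Let $q=p_c(1-1/(2\ell))$. Given the $p_c$-open edges, a fixed $p_c$-open path of length at most $\ell$ is $q$-open with probability at least $1/2$. The expectation is therefore at most $2\chi(q)\le C\ell$. ∎

*Proof of Lemma 3.4.* All clusters here are at level $p_c$. We first show that deleting a small set does not destroy the chance of finding a large cluster. Let $A\subset\mathbb T$ and $H=\mathbb T\setminus A$. Let $X$ be a uniform vertex of $\mathbb T$, and set $\mathcal C^H(X)=\emptyset$ if $X\in A$. We claim that, for some $c_3\in(0,1)$,
$$\mathbb P\big(|\mathcal C^H(X)|\ge s\big)\ge cs^{-1/2}\qquad\text{whenever }|A|\le c_3Vs^{-1/2}.\tag{8}$$

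Colour each vertex green independently with probability $1-e^{-h}$. Here $h=\alpha/s$, and $\alpha\le1$ is a small constant. Let $M$ be the probability that the cluster of $0$ in $\mathbb T$ contains a green vertex. Set $c_1=\alpha c_0$. Then Lemma 3.3(c) gives $M\ge c\sqrt h$.

Suppose $x\in H$ is connected to a green vertex in $\mathbb T$ but not in $H$. Then $\mathcal C^H(x)$ has no green vertex. Moreover, there is an edge from some $z\in\mathcal C^H(x)$ to some $u\in A$ such that $u$ is connected to a green vertex avoiding $\mathcal C^H(x)$. Given $\mathcal C^H(x)$ and its colours, this last event has probability at most $M$.

Summing over $x$ and over the edges $(z,u)$, the expected number of such $x$ is at most
$$M\sum_{(z,u)}\mathbb E\big[|\mathcal C^H(z)|e^{-h|\mathcal C^H(z)|}\big]\le CM|A|h^{-1/2},$$
where we used $ye^{-hy}\le y\wedge h^{-1}$ and Lemma 3.3(a). Hence
$$\mathbb E\big[1-e^{-h|\mathcal C^H(X)|}\big]\ge M\big(1-C|A|h^{-1/2}/V\big)\ge M/2,$$
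provided $c_3$ is small in terms of $\alpha$. The left side is at most $\mathbb P(|\mathcal C^H(X)|\ge s)+Ch\sqrt s$. So the probability in (8) is at least $(c\sqrt\alpha-C\alpha)s^{-1/2}$, which proves (8) for small $\alpha$.

Now reveal the clusters of independent uniform vertices $X_1,X_2,\dots$. Let $A_j$ be the union of the first $j$ clusters, and let $Y_j=|A_j\setminus A_{j-1}|$. Given the past, the edges inside $\mathbb T\setminus A_{j-1}$ have their original law. While $|A_{j-1}|\le c_3Vs^{-1/2}$, (8) and Lemma 3.3(a) give, for a small constant $\beta>0$,
$$\mathbb E\big[\mathbf 1_{\{Y_j<s\}}e^{\beta Y_j/s}\,\big|\,\text{past}\big]\le1-cs^{-1/2}+C\beta s^{-1/2}\le1.$$
The product of these variables, stopped when $|A_j|$ first exceeds $c_3Vs^{-1/2}$, is a nonnegative supermartingale. If all clusters have fewer than $s$ vertices, its final value is at least $\exp(\beta c_3Vs^{-3/2})$. Markov's inequality completes the proof. ∎

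## B Capacity of Large Connected Sets

*Proof of Lemma 3.6.* All clusters here are at level $p_c+\varepsilon$. Let $m=\lceil\varepsilon^{-2}\rceil$, and call a vertex *heavy* if its cluster has at least $m$ vertices. For $r\in\{1,2,4,\dots\}$ define
$$s_r=\min\{\lceil r^{9/2}\rceil,m\},\qquad k_r=\lceil tr^{1/4}\rceil,\qquad M_r=C_4\big(\varepsilon r^d+tr^{d-9/4}\big).$$
Call $v$ *$r$-crowded* if more than $M_r$ vertices of $B_r(v)$ lie in clusters of size at least $s_r$. Call it *crowded* if it is $r$-crowded for some $r$.

*Step 1: crowding is unlikely.* By Lemma 3.3(a),
$$E_r:=\sum_{y\in B_r(v)}\mathbb P(|\mathcal C(y)|\ge s_r)\le Cr^d(\varepsilon+r^{-9/4}).$$
Since $d\ge7$, we also have $k_rs_r\le4tr^{19/4}\le4tr^{d-9/4}$. We can therefore fix $C_4$ so that
$$M_r\ge2eE_r\qquad\text{and}\qquad M_r\ge2(D+1)k_rs_r.$$

Split each cluster of size at least $s_r$ into pieces by Lemma 3.1. If $v$ is $r$-crowded, there are at least $(M_r/2)^{k_r}$ ordered $k_r$-tuples of vertices of $B_r(v)$ lying in distinct pieces. For each such tuple $(y_i)$, the events $\{|\mathcal C(y_i)|\ge s_r\}$ occur disjointly. By BK and Markov's inequality,
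$$\mathbb P(v\text{ is $r$-crowded})\le(2E_r/M_r)^{k_r}\le e^{-tr^{1/4}}.$$

*Step 2: few heavy vertices are crowded.* Whether $v$ is $r$-crowded depends only on the edges inside $B=B_{r+Ls_r}(v)$, and $|B|\le Cr^{5d}$.

Delete the edges inside $B$. The original cluster of $v$ is covered by the remaining clusters of the vertices of $B$. So if $v$ is heavy, one of these has at least $m/|B|$ vertices. This last event is independent of the edges inside $B$. By Lemma 3.3(a), it has probability at most $C|B|^{3/2}\varepsilon$. Therefore
$$\mathbb P(v\text{ is heavy and crowded})\le C\varepsilon\sum_rr^{8d}e^{-tr^{1/4}}\le C\varepsilon e^{-t/2}.$$
By Markov's inequality, there are fewer than $m$ heavy crowded vertices, outside an event of probability $C\varepsilon^3Ve^{-t/2}=C\lambda^3e^{-t/2}$.

*Step 3: the capacity bound.* Suppose there are fewer than $m$ such vertices. Let $S$ be an open connected set with at least $t^3\varepsilon^{-2}$ vertices. Since $t\ge2$, all its vertices are heavy, and it contains a set $S'$ of $\lceil t^3\varepsilon^{-2}/2\rceil$ vertices that are not crowded.

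Let $R$ be the power of two with $t/\varepsilon\le R^2<4t/\varepsilon$. For $w\in S'$ we have $|S'\cap B_r(w)|\le M_r$ for every $r$. Using $R^{2-d}\le R^{-4}\le\varepsilon^2/t^2$ and $t\le\lambda$, we get
$$\sum_{x\in S'}g(x,w)\le C\sum_{r\le R}r^{2-d}M_r+|S'|\big(R^{2-d}+V^{-2/3}\big)\le C(\varepsilon R^2+t)+t+\frac{t^3}{\lambda^2}\le Ct.$$
Hence $\operatorname{cap}(S)\ge|S'|/(Ct)\ge ct^2\varepsilon^{-2}$. ∎
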